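\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{definition}[equation]{Definition}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\Delta}
\newcommand{\n}{\nabla}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ovl}[1]{\overline{#1}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}

\title{Area-decreasing minimal submanifolds}
\author{Claude}
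\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider minimal submanifolds whose Gauss map lies in the area-decreasing region of the Grassmannian.
We prove that they are stable in every dimension and codimension, although the volume integrand is not convex on this region.
We also disprove M.-T.~Wang's conjecture that the Dirichlet problem for the minimal surface system is solvable for area-decreasing data on convex domains.
On every smooth bounded convex domain in $\R^n$ with $n\ge3$, there is a real analytic map of rank one into $\R^2$ whose boundary values admit no solution.
On uniformly convex domains, a unique area-decreasing solution does exist when the condition is imposed on the secant planes of the boundary data.
\end{abstract}
\maketitle

\section{\bf Introduction}

This paper concerns area-decreasing solutions of the minimal surface system
\begin{equation}\label{eq:mss}
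g^{ij}\bd_i\bd_j u=0,\qquad g_{ij}=\delta_{ij}+\pair{\bd_iu,\bd_ju},
\end{equation}
for maps $u\colon\Omega\subset\R^n\to\R^m$.
A map is \emph{area-decreasing} if $|\wedge^2du|=\lambda_1\lambda_2<1$ everywhere, where $\lambda_1\ge\lambda_2\ge\cdots$ are the singular values of $du$.
The condition confines the Gauss map to a convex region of the Grassmannian \cite{JX99,W03a}, which plays the role of the hemisphere in codimension one.
Guided by this analogy, M.-T.~Wang made the following conjecture in 2003 \cite[Conjecture~3.5]{W03c}.
If $\Omega$ is a $C^2$ convex domain and $\phi\colon\ovl\Omega\to\R^m$ is area-decreasing, then \eqref{eq:mss} has a smooth solution with the boundary values of $\phi$, and this solution is volume-minimizing and unique among area-decreasing maps.
We show that the conjecture is false whenever $n\ge3$ and $m\ge2$, because a solution need not exist.
In the positive direction, we prove the infinitesimal form of its other two assertions without any restriction: every area-decreasing solution is strictly stable.

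Earlier work toward the conjecture is of three kinds.
(1) Existence holds for $m=1$ \cite{JS68} and for $n=2$ (see \cite{LO77}). It also holds when the data, or all but one of their components, are small in $C^2$ \cite{W04,DJX23}. The non-existence examples of Lawson--Osserman \cite{LO77} are large multiples of homotopically nontrivial maps between spheres and are far from area-decreasing.
(2) Stability and uniqueness have been derived from convexity of the volume integrand \cite{LW03,LW08,LT14,LOT19}. This covers distance-decreasing maps, and Lee--Tsui \cite{LT14} obtain stability when $|\wedge^2du|\le(p-1)^{-1/2}$, where $p\ge2$ bounds the rank of $du$.
(3) Tsai--Wang \cite{TW26} recently constructed calibrations for minimal graphs, again under a rank-dependent condition on the $2$-dilation.
Our stability theorem needs only $|\wedge^2du|<1$, whatever the rank.

We adopt the following conventions.
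Submanifolds are smooth and immersed, domains are bounded with smooth boundary, and $n,m\ge2$. (The case $m=1$ is included by adding a zero component.)
An $n$-plane in $\R^n\times\R^m$ is area-decreasing if it is the graph of an area-decreasing linear map.
In terms of the angles $\theta_j=\arctan\lambda_j$, this means $\theta_1+\theta_2<\pi/2$.
A submanifold is area-decreasing if all its tangent planes are. It need not be a graph globally.

We begin with stability.

\begin{thm}\label{thm:stable}
Let $M$ be a compact $n$-dimensional minimal submanifold with boundary in $\R^{n+m}$.
If $M$ is area-decreasing, then $M$ is strictly stable.
Moreover, every Jacobi field $V$ on $M$ satisfies
\begin{equation}\label{eq:jacobi-bound}
\max_M|V|^2\le\frac2{\mu_0}\max_{\bd M}|V|^2,
\quad\text{where}\quad
\mu_0=\min_{\bd M}\,(\cos2\theta_1+\cos2\theta_2)>0.
\end{equation}
\end{thm}

In particular, every noncompact area-decreasing minimal submanifold is stable, with no bound on its slope.
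The hypothesis cannot be relaxed to $\theta_1+\theta_2\le\pi/2$ with vertical planes allowed, since every hypersurface of $\R^n\times\R$, including the catenoid, satisfies that inequality.

The next theorem disproves the conjecture.
Its data satisfy $\wedge^2d\phi\equiv0$, so no smaller bound on the $2$-dilation would restore existence.

\begin{thm}\label{thm:nonexistence}
Let $n\ge3$, $m\ge2$, and let $\Omega\subset\R^n$ be any convex domain.
There is a real analytic map $\phi\colon\R^n\to\R^m$ of rank one such that no solution $u\in C^2(\Omega)\cap C^0(\ovl\Omega)$ of \eqref{eq:mss} agrees with $\phi$ on $\bd\Omega$.
\end{thm}

By the results in (1), the range of $n$ and $m$ is optimal.

Our last theorem gives a hypothesis under which the conjectured existence and uniqueness do hold.
Suppose $\Omega$ is uniformly convex and $\phi\in C^\infty(\bd\Omega;\R^m)$.
For distinct $x,y\in\bd\Omega$, define the \emph{secant map} $L_{x,y}\colon\R^n\to\R^m$ to be the linear map with
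\[
L_{x,y}=d\phi_x\ \text{ on }T_x\bd\Omega
\quad\text{and}\quad
L_{x,y}(y-x)=\phi(y)-\phi(x).
\]

\begin{thm}\label{thm:secant}
Let $\Omega\subset\R^n$ be uniformly convex and $\phi\in C^\infty(\bd\Omega;\R^m)$.
If
\begin{equation}\label{eq:secant}
\sup_{x\ne y}|\wedge^2L_{x,y}|<1,
\end{equation}
then there is exactly one area-decreasing solution $u\in C^\infty(\ovl\Omega;\R^m)$ of \eqref{eq:mss} with $u=\phi$ on $\bd\Omega$.
\end{thm}

Condition \eqref{eq:secant} is automatic for scalar data.
On a ball of radius $R$, it holds for every smooth $\phi\colon\ovl\Omega\to\R^m$ with
\begin{equation}\label{eq:ball}
\sup|\wedge^2d\phi|+R\,\sup|d\phi|\,\sup|D^2\phi|<1,
\end{equation}
where all norms are operator norms.
Unlike the hypothesis of \cite{W04}, this does not depend on the dimension.

Theorem~\ref{thm:stable} also yields a local form of the conjectured minimizing property.

\begin{cor}\label{cor:local-min}
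Let $u\in C^\infty(\ovl\Omega;\R^m)$ be an area-decreasing solution of \eqref{eq:mss} on any domain $\Omega$.
There is $\eps>0$ such that, for every Lipschitz map $v\ne u$ with $v=u$ on $\bd\Omega$ and $\norm{dv-du}_{L^\infty}<\eps$, the graph of $v$ has strictly larger volume than the graph of $u$.
\end{cor}

We do not decide whether an area-decreasing solution always minimizes volume globally, or whether it is always unique in its class when \eqref{eq:secant} fails.

The proof of stability starts from an idea in the work of T.-K.~Lee and M.-T.~Wang on almost isoclinic Lagrangians \cite{LW26a,LW26b}.
The idea is to replace convexity assumptions made in a graph chart by a concave function on a convex region of the Grassmannian, built from the cosines of pairs of angles.
The area-decreasing region carries the function $\mu=2\cos(\theta_1+\theta_2)\cos(\theta_1-\theta_2)$.
It is the lowest eigenvalue of the tensor $S^{[2]}$ of Tsui--Wang \cite{TW04}, whose determinant is studied in \cite{TTW23}.
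The new step here is to extend $\mu$ to pairs consisting of a plane and a normal vector, which we do in Section~\ref{sec:prelim}.
In Section~\ref{sec:stability}, we show that the square root of this extension is superharmonic along every Jacobi field, and Theorem~\ref{thm:stable} follows.
Section~\ref{sec:solvable} deduces Theorem~\ref{thm:secant} by the continuity method.

In \cite[Section~4]{LW26b}, a non-graphical submanifold is controlled by writing it as a graph over a different plane.
Similarly, in Section~\ref{sec:rank-one}, we build a minimal graph over a vertical plane whose projection to $\R^n$ folds.
We then show that any solution with our boundary data would have to follow the fold, which proves Theorem~\ref{thm:nonexistence}.

\section{\bf Preliminary}\label{sec:prelim}

\subsection{Area-decreasing condition}

Let $S$ be the reflection of $\R^n\times\R^m$ that equals $I$ on $\R^n$ and $-I$ on $\R^m$.
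Let $T$ be the graph of a linear map $L\colon\R^n\to\R^m$, and let $N=T^\perp$.
With respect to $T\oplus N$, write
\[
S=\begin{pmatrix}P&E\\E^*&-Q\end{pmatrix},
\]
where $P$ and $Q$ are symmetric and $E\colon N\to T$.
The identity $S^2=I$ gives
\begin{equation}\label{eq:blocks}
PE=EQ\quad\text{and}\quad E^*E=I-Q^2.
\end{equation}

Choose orthonormal bases $\{a_j\}$ of $\R^n$ and $\{b_j\}$ of $\R^m$ with $La_j=\tan\theta_j\,b_j$, where $\theta_j=0$ for $j>\min\{n,m\}$.
The vectors $\cos\theta_j\,a_j+\sin\theta_j\,b_j$ with $j\le n$ diagonalize $P$.
The vectors $\nu_j=-\sin\theta_j\,a_j+\cos\theta_j\,b_j$ with $j\le m$ diagonalize $Q$.
In both cases the $j$-th eigenvalue is
\[
c_j=\cos2\theta_j,\qquad c_1\le c_2\le\cdots\le1.
\]

\begin{definition}
For $V\in N$, let $Q_V\colon N\to N$ be the operator $Q_V\xi=Q\xi-\pair{V,\xi}V$.
We define $\mu(T,V)$ to be the sum of the two smallest eigenvalues of $Q_V$.
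\end{definition}

The function $\mu$ is continuous, and
\begin{equation}\label{eq:mu-zero}
\mu(T,0)=c_1+c_2=2\cos(\theta_1+\theta_2)\cos(\theta_1-\theta_2)
=\frac{2(1-\lambda_1^2\lambda_2^2)}{(1+\lambda_1^2)(1+\lambda_2^2)}.
\end{equation}
Thus $T$ is area-decreasing exactly when $\mu(T,0)>0$.
The variational characterization of eigenvalues gives
\begin{equation}\label{eq:ky-fan}
\mu(T,V)=\min\big\{\pair{Q_V\xi,\xi}+\pair{Q_V\eta,\eta}:\ \xi,\eta\in N\text{ orthonormal}\big\}.
\end{equation}
It follows that $\mu(T,\tau V)$ is non-increasing in $\tau\ge0$, and that
\begin{equation}\label{eq:mu-bounds}
\mu(T,0)-|V|^2\le\mu(T,V)\le2-|V|^2.
\end{equation}
For the upper bound, take $\xi$ parallel to $V$.

\subsection{Jacobi operator}

Let $M$ be a minimal submanifold with position vector $X$ and second fundamental form $A$.
For every $C^2$ function $F$ on the ambient space,
\begin{equation}\label{eq:restriction}
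\D(F|_M)=\tr_{TM}D^2F.
\end{equation}
Let $A^\xi$ be the shape operator of a normal vector $\xi$, and define $\cA$ on the normal bundle by $\pair{\cA\xi,\eta}=\tr(A^\xi A^\eta)$.
The Jacobi operator is $\cJ=\D^\perp+\cA$, and a Jacobi field is a normal field with $\cJ V=0$.
A compact $M$ is \emph{strictly stable} if the lowest Dirichlet eigenvalue of $-\cJ$ is positive.

We note why Theorem~\ref{thm:stable} cannot follow from convexity of the volume integrand $v(L)=\sqrt{\det(I+L^*L)}$.
The second derivative of $v$ at $\diag(\lambda_j)$ in the direction $\diag((1+\lambda_j^2)p_j)$ is
\[
v\cdot\Big(\sum_j(1-\lambda_j^2)p_j^2+\Big(\sum_j\lambda_jp_j\Big)^2\Big).
\]
For $\lambda=(2,\frac12,\frac12)$ and $p=(1,-1,-1)$, this equals $-v/2$.
It is therefore negative at nearby area-decreasing maps as well.

\section{\bf Stability}\label{sec:stability}

\subsection{An algebraic inequality}

The Laplacian of $\mu$ will involve a quadratic form with one negative direction.
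The following lemma shows that the gradient of $\mu$ controls this direction.

\begin{lemma}\label{lem:algebra}
Let $T$ be area-decreasing and $V\in N$.
Let $s\le r$ be the two smallest eigenvalues of $Q_V$, and suppose $\mu=s+r>0$.
Then there are orthonormal vectors $\xi,\eta\in N$ with $Q_V\xi=s\xi$ and $Q_V\eta=r\eta$ for which the following holds.
For $w=(a,b,a_0,b_0)\in T\oplus T\oplus\R\oplus\R$, set
\begin{align*}
q(w)&=\pair{(P-r)a,a}+\pair{(P-s)b,b}+a_0^2+b_0^2,\\
\ell(w)&=\pair{E\xi,a}+\pair{E\eta,b}+\pair{V,\xi}a_0+\pair{V,\eta}b_0.
\end{align*}
Then $q(w)\ge-\ell(w)^2/\mu$ for all $w$.
\end{lemma}

\begin{proof}
Assume first that
\begin{equation}\label{eq:generic}
c_1<c_2,\qquad\pair{V,\nu_1}\ne0,\qquad\pair{V,\nu_2}\ne0.
\end{equation}
Consider
\[
F(z)=\pair{(Q-z)^{-1}V,V}=\sum_j\frac{\pair{V,\nu_j}^2}{c_j-z}.
\]
It increases from $0$ to $\infty$ on $(-\infty,c_1)$, and from $-\infty$ to $\infty$ on $(c_1,c_2)$.
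So $F(z)=1$ has a root in each interval.
For such a root, $(Q-z)^{-1}V$ is an eigenvector of $Q_V$ with eigenvalue $z$, and its inner product with $V$ is $1$.
On the other hand, $Q_V\ge c_2$ as a quadratic form on $\{\nu_1,V\}^\perp$, so $Q_V$ has at most two eigenvalues below $c_2$.
Hence the two roots are $s$ and $r$.
For the corresponding unit eigenvectors $\xi$ and $\eta$, we have
\[
s<c_1<r<c_2,\qquad\alpha:=\pair{V,\xi}\ne0,\qquad\beta:=\pair{V,\eta}\ne0.
\]
The two smallest eigenvalues of $P$ are also $c_1$ and $c_2$.
Therefore $q$ has exactly one negative eigenvalue.

We now find the vector that represents $\ell$ with respect to $q$.
Put $\zeta=\beta\xi-\alpha\eta$.
Since $\zeta\perp V$, we have $Q\zeta=Q_V\zeta=s\beta\xi-r\alpha\eta$, and so
\begin{equation}\label{eq:zeta}
(Q-r)\zeta=(s-r)\beta\,\xi
\quad\text{and}\quad
(Q-s)\zeta=(s-r)\alpha\,\eta.
\end{equation}
Define
\[
w_*=\Big(\frac{E\zeta}{(s-r)\beta},\ \frac{E\zeta}{(s-r)\alpha},\ \alpha,\ \beta\Big).
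\]
By \eqref{eq:zeta} and $PE=EQ$, the bilinear form of $q$ satisfies $q(w_*,w)=\ell(w)$ for all $w$.
Next, $Q\xi=s\xi+\alpha V$, $Q\eta=r\eta+\beta V$, and $\pair{Q\zeta,V}=(s-r)\alpha\beta$.
Together with \eqref{eq:blocks}, these give
\begin{align*}
\pair{E\zeta,E\xi}&=\pair{\zeta,\xi}-\pair{Q\zeta,Q\xi}=\beta\big(1-s^2-(s-r)\alpha^2\big),\\
\pair{E\zeta,E\eta}&=\pair{\zeta,\eta}-\pair{Q\zeta,Q\eta}=\alpha\big(r^2-1-(s-r)\beta^2\big).
\end{align*}
Consequently,
\[
q(w_*)=\ell(w_*)=\Big(\frac{1-s^2}{s-r}-\alpha^2\Big)+\Big(\frac{r^2-1}{s-r}-\beta^2\Big)+\alpha^2+\beta^2=-\mu<0.
\]
Since $q$ has only one negative eigenvalue, it is non-negative on the $q$-orthogonal complement of $w_*$.
This complement contains $w+\mu^{-1}\ell(w)w_*$, and hence
\[
0\le q\big(w+\mu^{-1}\ell(w)w_*\big)=q(w)+\frac{\ell(w)^2}\mu.
\]

A general pair $(T,V)$ is a limit of pairs $(T_k,V_k)$ satisfying \eqref{eq:generic}: increase $\theta_1$ slightly and perturb $V$.
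Along a subsequence, the eigenvectors found above converge to orthonormal eigenvectors of $Q_V$ for $s$ and $r$.
Apply the inequality to the projections of $a$ and $b$ to $T_k$, and let $k\to\infty$.
\end{proof}

\subsection{Differential inequality and minimum principle}

In the rest of this section, $M$ is a compact area-decreasing minimal submanifold with boundary.
For a normal field $V$, we write $\mu_V(p)=\mu(T_pM,V(p))$.

\begin{prop}\label{prop:superharmonic}
Suppose $\cJ V=\kappa V$ for a constant $\kappa\ge0$, and let $p$ be an interior point with $\mu_V(p)>0$.
Then there is a smooth function $f$ near $p$ such that
\[
f\ge\mu_V,\qquad f(p)=\mu_V(p),\qquad\D\sqrt f\,(p)\le0.
\]
\end{prop}

\begin{proof}
Take $s,r,\xi,\eta$ from Lemma~\ref{lem:algebra} at $p$.
Extend $\xi$ and $\eta$ by parallel transport in the normal bundle along geodesics from $p$, and put
\[
f=\pair{Q_V\xi,\xi}+\pair{Q_V\eta,\eta}.
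\]
The first two assertions follow from \eqref{eq:ky-fan}.

Let $e_1,\ldots,e_n$ be an orthonormal basis of $T_pM$.
At $p$ we have $\n^\perp\xi=0$ and $\D^\perp\xi=0$.
Regarded as a map into $\R^{n+m}$, the field $\xi$ therefore satisfies
\[
\bd_k\xi=-A^\xi e_k\quad\text{and}\quad\D\xi=-\cA\xi
\]
at $p$. Here the tangential part of $\D\xi$ vanishes by the Codazzi equation and minimality.
Also,
\[
\D\pair{V,\xi}=\pair{\D^\perp V,\xi}=\kappa\pair{V,\xi}-\pair{V,\cA\xi}.
\]
Differentiating $\pair{Q_V\xi,\xi}=-\pair{S\xi,\xi}-\pair{V,\xi}^2$ at $p$, we get
\begin{align*}
\tfrac12\bd_k\pair{Q_V\xi,\xi}&=\pair{E\xi,A^\xi e_k}-\pair{V,\xi}\,\bd_k\pair{V,\xi},\\
-\tfrac12\D\pair{Q_V\xi,\xi}&=\sum_k\pair{PA^\xi e_k,A^\xi e_k}+\pair{Q_V\xi,\cA\xi}+|\n\pair{V,\xi}|^2+\kappa\pair{V,\xi}^2.
\end{align*}
The same formulas hold for $\eta$.
Since $s+r=f(p)$,
\[
\pair{Q_V\xi,\cA\xi}=(f-r)|A^\xi|^2
\quad\text{and}\quad
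\pair{Q_V\eta,\cA\eta}=(f-s)|A^\eta|^2.
\]
Set $w_k=\big(A^\xi e_k,\,A^\eta e_k,\,-\bd_k\pair{V,\xi},\,-\bd_k\pair{V,\eta}\big)$.
Adding the formulas for $\xi$ and $\eta$ gives $\bd_kf=2\ell(w_k)$ and
\[
-\tfrac12\D f=\sum_kq(w_k)+f\big(|A^\xi|^2+|A^\eta|^2\big)+\kappa\big(\pair{V,\xi}^2+\pair{V,\eta}^2\big).
\]
By Lemma~\ref{lem:algebra}, $\sum_kq(w_k)\ge-|\n f|^2/(4f)$.
Thus, at $p$,
\[
\D\sqrt f=\frac1{\sqrt f}\Big(\frac12\D f-\frac{|\n f|^2}{4f}\Big)\le-\big(|A^\xi|^2+|A^\eta|^2\big)\sqrt f\le0.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:min-principle}
Suppose $\cJ V=\kappa V$ with $\kappa\ge0$.
If $\mu_V\ge c>0$ on $\bd M$, then $\mu_V\ge c$ on $M$.
\end{cor}

\begin{proof}
Assume first that $\mu_V>0$ on all of $M$, and let $\eps>0$.
Suppose $\sqrt{\mu_V}-\eps|X|^2$ has its minimum at an interior point $p$.
Then $\sqrt f-\eps|X|^2$ has a local minimum at $p$, where $f$ is given by Proposition~\ref{prop:superharmonic}.
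This is impossible, since its Laplacian at $p$ is at most $-2n\eps$.
So the minimum lies on $\bd M$, and letting $\eps\to0$ gives $\mu_V\ge c$.

In general, consider the set of $\tau\in[0,1]$ for which $\mu_{\tau V}>0$ on $M$.
It is open, and it contains $0$ because $M$ is area-decreasing.
On $\bd M$ we have $\mu_{\tau V}\ge\mu_V\ge c$.
By the first paragraph, $\mu_{\tau V}\ge c$ on $M$ for every $\tau$ in the set.
Hence the set is also closed, and it contains $1$.
\end{proof}

\subsection{Stability and consequence}

We now apply the minimum principle to large multiples of a given normal field.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $\cJ V=\kappa V$ with $\kappa\ge0$, and take any $\tau>0$ with $\tau^2\max_{\bd M}|V|^2<\mu_0$.
By \eqref{eq:mu-bounds}, $\mu_{\tau V}>0$ on $\bd M$.
Corollary~\ref{cor:min-principle} gives $\mu_{\tau V}>0$ on $M$, and then \eqref{eq:mu-bounds} gives $\tau^2|V|^2<2$ on $M$.
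This proves \eqref{eq:jacobi-bound} for every such $V$.
In particular, $V=0$ if $V$ vanishes on $\bd M$.
So $-\cJ$ has no non-positive Dirichlet eigenvalue.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local-min}]
Let $M$ be the graph of $u$.
The assignment $w\mapsto V=(0,w)^\perp$ is a smooth isomorphism from $\ovl\Omega\times\R^m$ to the normal bundle.
For $w\in C_c^\infty(\Omega;\R^m)$, the second derivative of volume in the direction $w$ is $\int_M\big(|\n^\perp V|^2-\pair{\cA V,V}\big)$.
Since $\cA$ is bounded and $M$ is strictly stable, this dominates a positive multiple of $\norm V_{H^1}^2$.
It is therefore at least $c\int_\Omega|dw|^2$ for some $c>0$.
By density, the same lower bound holds for $w=v-u$.
The first derivative of volume vanishes, and the Taylor remainder is at most $C\eps\int_\Omega|dw|^2$ when $\norm{dw}_{L^\infty}<\eps\le1$.
Any $\eps<\min\{1,c/(2C)\}$ has the required property.
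\end{proof}

\section{\bf Solvable case}\label{sec:solvable}

In this section, $\Omega$ and $\phi$ satisfy the hypotheses of Theorem~\ref{thm:secant}.
Fix $\gamma\in(0,1)$.
Let $\cZ$ be the set of pairs $(\tau,u)\in[0,1]\times C^{2,\gamma}(\ovl\Omega;\R^m)$ such that $u$ solves \eqref{eq:mss}, is area-decreasing on $\ovl\Omega$, and equals $\tau\phi$ on $\bd\Omega$.
By Schauder theory, every such $u$ is smooth on $\ovl\Omega$.

\subsection{A priori estimates}

The boundary estimate below is a vector-valued form of the classical bounded slope argument.

\begin{lemma}\label{lem:gradient}
There is $c>0$ such that $|du|\le c^{-1}$ and $|\wedge^2du|\le1-c$ on $\ovl\Omega$ for all $(\tau,u)\in\cZ$.
\end{lemma}

\begin{proof}
Fix $x\in\bd\Omega$ with inward unit normal $\nu$, and let $\pi$ be the orthogonal projection to $T_x\bd\Omega$.
For $y\in\bd\Omega\setminus\{x\}$,
\begin{equation}\label{eq:slope}
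\phi(y)-\phi(x)-d\phi_x(\pi(y-x))=\pair{y-x,\nu}\,L_{x,y}\nu.
\end{equation}
The left side is $O(|y-x|^2)$.
By uniform convexity, $\pair{y-x,\nu}$ is at least a fixed positive multiple of $|y-x|^2$.
Thus $K_0=\sup_{x\ne y}|L_{x,y}|$ is finite.
Let $k_0<1$ be the supremum in \eqref{eq:secant}.

For $\omega\in\R^m$, put $b=\sup_y\pair{L_{x,y}\nu,\omega}$ and consider the function
\[
y\longmapsto\big\langle u(y)-\tau\phi(x)-\tau\,d\phi_x(\pi(y-x)),\,\omega\big\rangle-\tau b\,\pair{y-x,\nu}.
\]
It is annihilated by $g^{ij}\bd_i\bd_j$, and it is non-positive on $\bd\Omega$ by \eqref{eq:slope}.
So it is non-positive in $\Omega$.
It vanishes at $x$, whence $\pair{\bd_\nu u(x),\omega}\le\tau b$.
Since $\omega$ is arbitrary, $du_x$ lies in the closed convex hull of the maps $\tau L_{x,y}$.

Among linear maps with a prescribed restriction to $T_x\bd\Omega$, the map $L\mapsto\wedge^2L$ is affine.
Hence $|du_x|\le K_0$ and $|\wedge^2du_x|\le k_0$.
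By \eqref{eq:mu-zero},
\[
\mu(T,0)\ge c_*:=\frac{2(1-k_0^2)}{(1+K_0^2)^2}
\]
along the boundary of the graph.
Corollary~\ref{cor:min-principle} with $V=0$ extends this bound to the whole graph.
Using \eqref{eq:mu-zero} again, we get $1+\lambda_1^2\le2/c_*$ and $\lambda_1^2\lambda_2^2\le1-c_*/2$ on $\ovl\Omega$.
\end{proof}

For the second derivatives, we use two known results.
The first is Wang's Bernstein theorem \cite{W03b} (see also \cite[Theorem~3.2]{W03c}): an entire smooth solution of \eqref{eq:mss} with $\sup|du|<\infty$ and $\sup|\wedge^2du|<1$ is affine.
The second is Krylov's boundary estimate \cite[Theorem~9.31]{GT01}.
Suppose $v\in C^2(B_R^+)\cap C^0(\ovl{B_R^+})$ solves a uniformly elliptic equation $a^{ij}\bd_i\bd_jv=0$ in a half-ball and vanishes on $\{x_n=0\}$.
Then, for $\rho\le R$,
\begin{equation}\label{eq:krylov}
\osc_{B_\rho^+}\frac v{x_n}\le C\Big(\frac\rho R\Big)^{\gamma_0}\osc_{B_R^+}\frac v{x_n},
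\end{equation}
where $C$ and $\gamma_0>0$ depend only on $n$ and the ellipticity.

\begin{prop}\label{prop:compact}
The set $\cZ$ is compact.
\end{prop}

\begin{proof}
We claim that $|D^2u|$ is uniformly bounded on $\cZ$.
If not, there are $(\tau_k,u_k)\in\cZ$ and $x_k\in\ovl\Omega$ with
\[
\rho_k^{-1}:=|D^2u_k(x_k)|=\max_{\ovl\Omega}|D^2u_k|\to\infty.
\]
The maps $v_k(x)=\rho_k^{-1}\big(u_k(x_k+\rho_kx)-u_k(x_k)\big)$ solve \eqref{eq:mss} and obey the bounds of Lemma~\ref{lem:gradient}.
They also satisfy $|D^2v_k|\le1=|D^2v_k(0)|$.
The coefficients of the equation are thus uniformly elliptic and uniformly Lipschitz.
By the interior and boundary Schauder estimates, a subsequence converges locally in $C^2$, up to the boundary, to a solution $v$ with $|D^2v(0)|=1$.

The limit is defined on $\R^n$, or on a closed half-space with affine boundary values.
In the first case, $v$ is affine by Wang's theorem.
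In the second, choose coordinates in which the half-space is $\{x_n\ge0\}$, and subtract from each component of $v$ an affine function with the same boundary values.
The difference is $O(x_n)$, because $dv$ is bounded.
Letting $R\to\infty$ in \eqref{eq:krylov} shows that it is a multiple of $x_n$.
Both cases contradict $|D^2v(0)|=1$, and the claim follows.

Schauder estimates now bound $\cZ$ in $C^{3,\gamma}$.
Limits remain area-decreasing by Lemma~\ref{lem:gradient}, so $\cZ$ is compact.
\end{proof}

\subsection{Existence and uniqueness}

Theorem~\ref{thm:stable} allows us to continue every solution in both directions of $\tau$.

\begin{proof}[Proof of Theorem~\ref{thm:secant}]
Let $(\tau,u)\in\cZ$.
The linearization of \eqref{eq:mss} at $u$ is $g^{ij}\bd_i\bd_j$ plus first-order terms, so its Dirichlet problem is Fredholm of index zero.
The mean curvature vector of a graph is $(0,g^{ij}\bd_i\bd_ju)^\perp$.
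Hence an element $w$ of the kernel gives a Jacobi field $(0,w)^\perp$ that vanishes on the boundary, and $w=0$ by Theorem~\ref{thm:stable}.

The area-decreasing condition is open.
By the implicit function theorem, the projection $\cZ\to[0,1]$ is therefore a local homeomorphism.
By Proposition~\ref{prop:compact}, the number of points in a fiber is finite and locally constant.
Over $\tau=0$, the maximum principle leaves only $u=0$.
So there is exactly one point over $\tau=1$.
\end{proof}

It remains to justify \eqref{eq:ball}.
On a sphere of radius $R$, we have $\pair{y-x,\nu}=|y-x|^2/(2R)$.
For $\phi$ defined on the ball, Taylor's formula then gives $L_{x,y}=d\phi_x+\pair{\nu,\cdot}\,a$ with $|a|\le R\sup|D^2\phi|$.
The operator $\wedge^2L_{x,y}-\wedge^2d\phi_x$ vanishes on $\wedge^2T_x\bd\Omega$ and sends $\nu\wedge e$ to $a\wedge d\phi_x(e)$ for $e\perp\nu$.
Its norm is at most $|a|\,|d\phi_x|$, so \eqref{eq:ball} implies \eqref{eq:secant}.

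\section{\bf Rank-one case}\label{sec:rank-one}

This section is devoted to Theorem~\ref{thm:nonexistence}, and we assume $n\ge3$.
It suffices to take $m=2$, since a component of a solution vanishes if its boundary values do.

The convex domain $\Omega$ has a boundary point where all principal curvatures are positive, for instance a point farthest from the origin.
Choose Euclidean coordinates $x=(x',x_n)$ in which $\{x_n=0\}$ cuts off a small cap around this point.
This hyperplane meets $\bd\Omega$ transversally, at points where all principal curvatures are positive.
Put
\[
\chi(x')=x_1^2-x_2^2,\qquad p_\delta(x)=x_n-\delta\chi(x'),\qquad U_\delta=\{x':(x',\delta\chi(x'))\in\Omega\}.
\]
For small $|\delta|$, the sets $U_\delta$ form a smooth family of uniformly convex domains in $\R^{n-1}$, and
\begin{equation}\label{eq:rim}
\bd\Omega\cap\{p_\delta=0\}=\{(x',\delta\chi(x')):x'\in\bd U_\delta\}.
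\end{equation}
Denote the coordinates of the target $\R^2$ by $(t,y)$.
Our boundary data are
\begin{equation}\label{eq:data}
\phi_K(x)=\big(Kp_\delta(x),\ \eps\sin(Kp_\delta(x))\big),
\end{equation}
with $\eps,\delta>0$ small and fixed, and $K$ large.
This map is real analytic and has rank one everywhere.

\subsection{A minimal graph over a vertical plane}

As $K\to\infty$, the graph of $\phi_K|_{\bd\Omega}$ converges locally to the product of the set \eqref{eq:rim} with the curve $y=\eps\sin t$.
We span this product by a minimal graph over the $(x',t)$-plane.

\begin{lemma}\label{lem:model}
For every $\varrho\in(0,1)$, there are $\eps,\delta\in(0,\varrho)$ and a map
\[
W=(h,f)\colon\R^{n-1}\times\R/2\pi\Z\to\R^2
\]
with $\norm W_{C^3}\le\varrho$ such that $U_\delta$ is as above and the following hold.
\begin{enumerate}
\item $W$ solves \eqref{eq:mss} in the variables $(x',t)$ on $\ovl U_\delta\times\R$.
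\item $h=\delta\chi$ and $f=\eps\sin t$ on $\bd U_\delta\times\R$.
\item There are $x_0'\in U_\delta$ and $t_1<t_2$ with $h(x_0',t_1)>h(x_0',t_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\ovl U_\delta$ with $\ovl U_0$ by diffeomorphisms that depend smoothly on $\delta$ and equal the identity at $\delta=0$.
At $\eps=\delta=0$ and $W=0$, the linearization of (1) and (2) is the Dirichlet problem for the Laplacian on $U_0\times\R/2\pi\Z$.
The implicit function theorem gives a unique small solution $(h_{\eps,\delta},f_{\eps,\delta})$ in $C^{3,\gamma}$, depending smoothly on $(\eps,\delta)$ near $(0,0)$.
We extend it to all $x'$ with $C^3$ norm $O(|\eps|+|\delta|)$.

Uniqueness shows that $f_{\eps,\delta}$ is odd in $t$, and the maximum principle shows that $h_{\eps,0}=0$.
Fix a small $\eps>0$ and write $f_0=f_{\eps,0}$.
A non-constant periodic function is not monotone.
For (3), it is therefore enough to show that $h_{\eps,\delta}$ depends on $t$ for all sufficiently small $\delta>0$.

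Suppose instead that $h_{\eps,\delta}$ is independent of $t$ on $\ovl U_\delta\times\R$ along a sequence $\delta\to0$.
Then $\dot h=\lim_{\delta\to0}h_{\eps,\delta}/\delta$ is a function of $x'$ alone, and it equals $\chi$ on $\bd U_0$.
Divide the equation for $h_{\eps,\delta}$ by $\delta$ and pass to the limit.
This gives
\begin{equation}\label{eq:hdot}
\D_{x'}\dot h=\frac{D^2\dot h\,(D_{x'}f_0,D_{x'}f_0)}{1+|Df_0|^2}
\quad\text{on }\ovl U_0\times\R.
\end{equation}
At $t=0$, the right side vanishes because $f_0$ is odd in $t$.
So $\dot h$ is harmonic, and hence $\dot h=\chi$.
Equation \eqref{eq:hdot} now says that $(\bd_1f_0)^2=(\bd_2f_0)^2$ on $\ovl U_0\times\R$.

Take $x'\in\bd U_0$ where the outward normal points along the $x_1$-axis.
At $(x',\pi/2)$ we have $\bd_2f_0=0$, since the boundary values of $f_0$ do not depend on $x'$.
But the non-constant function $f_0$ attains its maximum $\eps$ at this point, so $\bd_1f_0\ne0$ there by Hopf's lemma.
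This contradiction proves (3).
\end{proof}

\subsection{Distance comparison}

We next show that a solution with the data \eqref{eq:data} must stay close to the graph of $W$.
Barriers made from the squared distance to a minimal graph appear in Savin's work \cite{S18}. We use a weighted version.

Fix $R$ with $\Omega\subset B_R(0)$, and put $\sigma=1/(5R)$.
Let $M$ be the graph over $\ovl\Omega$ of a solution $u\in C^2(\Omega;\R^2)\cap C^0(\ovl\Omega;\R^2)$ of \eqref{eq:mss}.
For a non-negative continuous function $F$, write
\[
\norm F_M=\max_M\frac F{\cosh\sigma t}
\quad\text{and}\quad
\norm F_{\bd M}=\max_{\bd M}\frac F{\cosh\sigma t}.
\]

\begin{lemma}\label{lem:weighted}
Let $F$ be continuous on $M$ and $C^2$ in the interior, and let $a,b\ge0$.
If $\D F\ge-a\cosh\sigma t$ in the interior and $F\le b\cosh\sigma t$ on $\bd M$, then $F\le2(R^2a+b)\cosh\sigma t$ on $M$.
\end{lemma}

\begin{proof}
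By \eqref{eq:restriction}, $\D t=0$ and
\[
\D|x|^2=2\big(n-|\n t|^2-|\n y|^2\big)\ge2(n-2)\ge2.
\]
The function $G=(2R^2-|x|^2)\cosh\sigma t$ therefore satisfies
\[
\D G\le(-2+4R\sigma+2R^2\sigma^2)\cosh\sigma t\le-\cosh\sigma t.
\]
Also, $R^2\cosh\sigma t\le G\le2R^2\cosh\sigma t$.
Hence $F-(a+bR^{-2})G$ is subharmonic and non-positive on $\bd M$, and the maximum principle applies.
\end{proof}

For $W$ as in Lemma~\ref{lem:model}, define $\Phi\colon\R^{n+2}\to\R^2$ by
\[
\Phi(x,t,y)=(x_n,y)-W(x',t).
\]

\begin{prop}\label{prop:comparison}
Let $\eps,\delta,W$ be given by Lemma~\ref{lem:model}, where $\varrho$ is small in terms of $n$ and $R$.
Suppose that, along a sequence $K\to\infty$, there are solutions in $C^2(\Omega)\cap C^0(\ovl\Omega)$ with boundary values $\phi_K$ and graphs $M_K$.
Then $\norm{|\Phi|^2}_{M_K}\to0$.
\end{prop}

\begin{proof}
Write $M=M_K$ and $\psi=\dist(x',U_\delta)$.
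At any point of $\R^{n+2}$, the kernel $T_0$ of $d\Phi$ is the graph of $dW$.
So $-\tr_{T_0}D^2\Phi$ is the left side of \eqref{eq:mss} evaluated on $W$.
This vanishes for $x'\in\ovl U_\delta$, and $\norm W_{C^3}\le1$, so its norm is at most a dimensional constant times $\psi$.

Let $T$ be a tangent plane of $M$ with orthonormal basis $\{e_k\}$, and let $\Pi$ denote orthogonal projections.
Since $d\Phi\,d\Phi^*=I+dW\,dW^*\ge I$, the Hilbert--Schmidt norm satisfies
\[
|\Pi_T-\Pi_{T_0}|^2=2\sum_k|\Pi_{T_0^\perp}e_k|^2\le2\sum_k|d\Phi(e_k)|^2=2|\n\Phi|^2.
\]
By \eqref{eq:restriction}, there is thus a dimensional constant $C_n$ with $|\D\Phi|\le C_n(\varrho|\n\Phi|+\psi)$ on $M$.
The maximum principle gives $|y|\le\eps$ on $M$, and so $|\Phi|\le R+2$.
It follows that
\[
\D|\Phi|^2\ge2|\n\Phi|^2-2C_n|\Phi|\big(\varrho|\n\Phi|+\psi\big)\ge-C_n^2\varrho^2|\Phi|^2-2C_n(R+2)\psi.
\]
Take $\varrho\le(2RC_n)^{-1}$.
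Lemma~\ref{lem:weighted} then gives
\begin{equation}\label{eq:absorb}
\norm{|\Phi|^2}_M\le\tfrac12\norm{|\Phi|^2}_M+4C_nR^2(R+2)\norm\psi_M+2\norm{|\Phi|^2}_{\bd M}.
\end{equation}

The function $\psi$ is convex, so it is the supremum of the affine functions below it.
Each of these is harmonic on $M$.
Applying Lemma~\ref{lem:weighted} to them yields $\norm\psi_M\le2\norm\psi_{\bd M}$.
Together with \eqref{eq:absorb}, this shows that
\[
\norm{|\Phi|^2}_M\le C(n,R)\,\norm{\psi+|\Phi|^2}_{\bd M}.
\]

On $\bd M$ we have $x\in\bd\Omega$, $t=Kp_\delta(x)$, and $y=\eps\sin t$.
The function
\[
(x,t)\longmapsto\psi(x')+|\Phi(x,t,\eps\sin t)|^2
\]
is continuous on the compact set $\bd\Omega\times\R/2\pi\Z$ and does not depend on $K$.
By \eqref{eq:rim} and Lemma~\ref{lem:model}(2), it vanishes wherever $p_\delta(x)=0$.
Its quotient by $\cosh(\sigma Kp_\delta(x))$ therefore tends to zero uniformly as $K\to\infty$.
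\end{proof}

\subsection{Non-existence}

It remains to observe that a continuous graph cannot follow the fold in Lemma~\ref{lem:model}(3).

\begin{proof}[Proof of Theorem~\ref{thm:nonexistence}]
Fix $\eps,\delta,W$ as in Proposition~\ref{prop:comparison}, and take $x_0',t_1,t_2$ from Lemma~\ref{lem:model}(3).
We claim that $\phi_K$ admits no solution once $K$ is large.
Suppose instead that solutions $u_K=(u_K^1,u_K^2)$ exist along a sequence $K\to\infty$.

The line $\{x'=x_0'\}$ meets $\ovl\Omega$ in a segment $\{x_0'\}\times[z_-,z_+]$.
Since $x_0'\in U_\delta$, we have $z_-<\delta\chi(x_0')<z_+$.
By \eqref{eq:data}, for large $K$,
\[
u_K^1(x_0',z_-)<t_1<t_2<u_K^1(x_0',z_+).
\]
The intermediate value theorem gives $z_1\in(z_-,z_+)$ with $u_K^1(x_0',z_1)=t_1$, and then $z_2\in(z_1,z_+)$ with $u_K^1(x_0',z_2)=t_2$.
By Proposition~\ref{prop:comparison}, for $i=1,2$,
\[
|z_i-h(x_0',t_i)|^2\le\cosh(\sigma t_i)\,\norm{|\Phi|^2}_{M_K}\longrightarrow0.
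\]
Since $z_1<z_2$ for every large $K$, we conclude that $h(x_0',t_1)\le h(x_0',t_2)$.
This contradicts Lemma~\ref{lem:model}(3).
\end{proof}

\begin{thebibliography}{TTW23}

\bibitem[DJX23]{DJX23}
Q.~Ding, J.~Jost, and Y.~L.~Xin, \emph{Existence and non-existence of minimal graphs}, J. Math. Pures Appl. \textbf{179} (2023), 391--424.

\bibitem[GT01]{GT01}
D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, Classics in Mathematics, Springer, 2001.

\bibitem[JS68]{JS68}
H.~Jenkins and J.~Serrin, \emph{The Dirichlet problem for the minimal surface equation in higher dimensions}, J. Reine Angew. Math. \textbf{229} (1968), 170--187.

\bibitem[JX99]{JX99}
J.~Jost and Y.~L.~Xin, \emph{Bernstein type theorems for higher codimension}, Calc. Var. Partial Differential Equations \textbf{9} (1999), 277--296.

\bibitem[LO77]{LO77}
H.~B.~Lawson, Jr. and R.~Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. \textbf{139} (1977), 1--17.

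\bibitem[LOT19]{LOT19}
Y.-I.~Lee, Y.~S.~Ooi, and M.-P.~Tsui, \emph{Uniqueness of minimal graph in general codimension}, J. Geom. Anal. \textbf{29} (2019), 121--133.

\bibitem[LT14]{LT14}
Y.-I.~Lee and M.-P.~Tsui, \emph{Stability of the minimal surface system and convexity of area functional}, Trans. Amer. Math. Soc. \textbf{366} (2014), 3357--3371.

\bibitem[LW03]{LW03}
Y.-I.~Lee and M.-T.~Wang, \emph{A stability criterion for nonparametric minimal submanifolds}, Manuscripta Math. \textbf{112} (2003), 161--169.

\bibitem[LW08]{LW08}
Y.-I.~Lee and M.-T.~Wang, \emph{A note on the stability and uniqueness for solutions to the minimal surface system}, Math. Res. Lett. \textbf{15} (2008), 197--206.

\bibitem[LW26a]{LW26a}
T.-K.~Lee and M.-T.~Wang, \emph{Almost isoclinic Lagrangian submanifolds}, arXiv:2608.14444.

\bibitem[LW26b]{LW26b}
T.-K.~Lee and M.-T.~Wang, \emph{Almost isoclinic Lagrangian mean curvature flow}, arXiv:2611.36660.

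\bibitem[S18]{S18}
O.~Savin, \emph{Viscosity solutions and the minimal surface system}, in Nonlinear analysis in geometry and applied mathematics, Part~2, International Press, 2018.

\bibitem[TTW23]{TTW23}
C.-J.~Tsai, M.-P.~Tsui, and M.-T.~Wang, \emph{A new monotone quantity in mean curvature flow implying sharp homotopic criteria}, preprint, 2023.

\bibitem[TW04]{TW04}
M.-P.~Tsui and M.-T.~Wang, \emph{Mean curvature flows and isotopy of maps between spheres}, Comm. Pure Appl. Math. \textbf{57} (2004), 1110--1126.

\bibitem[TW26]{TW26}
C.-J.~Tsai and M.-T.~Wang, \emph{Calibrating forms for minimal graphs in arbitrary codimension}, arXiv:2604.04336.

\bibitem[W03a]{W03a}
M.-T.~Wang, \emph{Gauss maps of the mean curvature flow}, Math. Res. Lett. \textbf{10} (2003), 287--299.

\bibitem[W03b]{W03b}
M.-T.~Wang, \emph{On graphic Bernstein type results in higher codimension}, Trans. Amer. Math. Soc. \textbf{355} (2003), 265--271.

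\bibitem[W03c]{W03c}
M.-T.~Wang, \emph{Remarks on a class of solutions to the minimal surface system}, arXiv:math/0303041.

\bibitem[W04]{W04}
M.-T.~Wang, \emph{The Dirichlet problem for the minimal surface system in arbitrary dimensions and codimensions}, Comm. Pure Appl. Math. \textbf{57} (2004), 267--281.

\end{thebibliography}

\end{document}
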